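\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Flat}{\operatorname{Flat}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
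\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}

\begin{document}

\title{A Belyi theorem for moduli of logarithmic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, in each genus $g \geq 2$, every subvariety of the moduli space of curves that is defined over $\Q$ is dominated, generically finitely, by a space of maps to a toric variety with prescribed contact orders, taken modulo the torus. In particular, a curve is defined over a number field if and only if some list of contact orders determines it up to Galois conjugation. We also show that these spaces have arbitrary singularities, already for smooth curves of genus two.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The stable logarithmic maps of Chen~\cite{Chen}, Abramovich--Chen~\cite{AC}, and Gross--Siebert~\cite{GS} compactify the space of curves that meet a boundary divisor with prescribed contact orders. Wise~\cite{Wise} proved that a minimal logarithmic map from a curve is determined, in the category of fine logarithmic schemes, by its underlying map and its discrete type. He deduced that the moduli space is finite over the space of ordinary stable maps, and so has a projective coarse space when the target is projective.

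We ask which spaces arise in this way, and how much the discrete data determine without the underlying map. For toric targets and genus $0$ or $1$, the locus of nondegenerate maps is smooth and the contact orders never determine a modulus of the curve; see \cite{Ran,RSW} for the compactifications. We will show that in every higher genus the contact orders can impose any algebraic condition defined over $\Q$.

Give $\PP^r$ its toric logarithmic structure, and fix contact orders $u = (u_1, \ldots, u_m)$, with $u_i \in \Z^r$ and $\sum u_i = 0$. In the stack of stable logarithmic maps of genus $g$ with these contact orders, consider the open substack where the minimal logarithmic structure is trivial. It parameterizes smooth marked curves $(C, p_1, \ldots, p_m)$ with $r$ rational functions that are units away from the markings and have orders $u_i$ at $p_i$. It is a $\Gm^r$-torsor over the \emph{higher double ramification locus}
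\begin{equation*}
\DR_g(u) \subset \MM_{g,m},
\end{equation*}
the closed substack on which the $r$ line bundles $\OO(\sum_i u_{ij} p_i)$ vanish in the relative Picard scheme. We regard these as stacks over $\Q$.

\begin{theorem} \label{thm:main}
Let $g \geq 2$ and $n \geq 0$, and let $Z \subset \MM_{g,n}$ be an integral, locally closed substack over $\Q$. There are integers $r$ and $m \geq n$, and contact orders $u$, such that the map $\DR_g(u) \rightarrow \MM_{g,n}$ forgetting the last $m-n$ markings factors through $Z$ and has a finite, nonempty fiber over the generic point of $Z$.
\end{theorem}

Note that the theorem controls all of $\DR_g(u)$, with its scheme structure, and not only one component. The case where $Z$ is a point is an analogue of Belyi's theorem~\cite{Belyi}.

\begin{corollary} \label{cor:belyi}
A smooth projective complex curve $C$ of genus $g \geq 2$ is defined over $\overline\Q$ if and only if it underlies a point of a zero-dimensional $\DR_g(u)$. In that case $u$ can be chosen so that the domain of every nondegenerate logarithmic map of genus $g$ with contact orders $u$ is a Galois conjugate of $C$.
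\end{corollary}
\begin{proof}
The points of a zero-dimensional stack of finite type over $\Q$ are algebraic. Conversely, apply the theorem to the closed point of $\MM_g$ defined by $C$.
\end{proof}

The virtual classes attached to the loci $\DR_g(u)$ are tautological~\cite{HS,MR}, whereas $\overline\MM_{g,n}$ can have nontautological algebraic classes, already in genus two~\cite{GP}. The irreducible components of these loci account for all algebraic classes.

\begin{corollary} \label{cor:chow}
Let $g \geq 2$. The rational Chow groups of $\overline\MM_{g,n}$ over $\overline\Q$ are spanned by the pushforwards of the classes $[\overline W]$, where $W$ is an irreducible component of some $\DR_g(u)_{\overline\Q}$ and $\overline W$ is its closure in $\overline\MM_{g,m}$.
\end{corollary}
\begin{proof}
By the theorem, these pushforwards include a positive multiple of the closure of each subvariety of $\MM_{g,n}$ over $\overline\Q$. Such closures span the rational Chow groups, by Chow's moving lemma on a smooth projective finite cover of $\overline\MM_{g,n}$ (which exists by~\cite{BP}).
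\end{proof}

The local structure is as complicated as possible: Murphy's law, in the sense of Vakil~\cite{Vakil}, holds over $\Q$ in each fixed genus.

\begin{theorem} \label{thm:murphy}
Let $g \geq 2$, and let $y$ be a complex point of a scheme $Y$ of finite type over $\Q$. There are contact orders $u$ and a point of $\DR_g(u)_{\CC}$ whose complete local ring is a power series ring in finitely many variables over $\widehat\OO_{Y_{\CC},y}$.
\end{theorem}

Both theorems fail when $g \leq 1$ (Section~\ref{sec:example}). We work only in characteristic zero, we give no bounds on $r$ and $m$, and we do not claim that the generic fiber in Theorem~\ref{thm:main} is reduced.

The difficulty is that contact orders record only the multiplicative structure of a function field. They do not directly see a relation such as $f + f' = 1$. We recover addition from a tangency. Two translates of the theta divisor, pulled back to $C \times C$, are tangent when four canonical divisors form a harmonic quadruple. The sum of their intersection points lies in a known divisor class, so finitely many linear equivalences force the tangency to persist. Harmonic quadruples then determine the field, as in von Staudt's construction.

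\subsection*{Earlier work}

The closest result is Zilber's theorem~\cite{Zilber}, conjectured by Bogomolov, Korotiaev, and Tschinkel~\cite{BKT}: over an algebraically closed field, a curve of genus at least two can be recovered from the abstract group of points of its Jacobian together with the subset of points on the curve. See \cite{CH,CDH} for generalizations, and \cite{KLOS} for reconstruction from linear equivalence in higher dimension. Zilber's theorem concerns isomorphisms. To control a moduli space we need a statement about maps that need not be surjective, that are only known to preserve linear equivalence in one direction, and that take values in a curve over a ring. This is Theorem~\ref{thm:rigidity}. Its proof uses no model theory, but the idea of obtaining a field from tangency comes from there~\cite{HZ}. The use of the Gauss map of the theta divisor goes back to Andreotti~\cite{Andreotti}.

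Corrigan, Nabijou, and Simms~\cite{CNS} showed that every toric singularity occurs on a space of logarithmic maps to an Artin fan. Those singularities come from the minimal monoids on the boundary, while those of Theorem~\ref{thm:murphy} occur where the minimal monoid is trivial. Our proof passes through representation schemes, whose universality is due to Kapovich and Millson~\cite{KM}.

\subsection*{Conventions and notation}

Curves are smooth and proper, with geometrically connected fibers. Outside Section~\ref{sec:example}, $k$ is an algebraically closed field of characteristic zero, $C$ is a curve of genus $g \geq 2$ over $k$, and $V = H^0(C, \omega_C)$. The letter $R$ denotes a local $\Q$-algebra, not necessarily noetherian. \emph{Almost all} means all but finitely many, and \emph{general} means in a dense Zariski open subset. A point is \emph{generic} over a subfield if it lies on no proper closed subset defined over that subfield. We use the standard properties of the theta divisor $\Theta \subset \Pic^{g-1}$, for which see~\cite{ACGH}.

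\section{A reduction to rigidity}
\label{sec:reduction}

\begin{definition}
A \emph{realization} of a subset $S \subset C(k)$ over $R$ is a curve $X$ of genus $g$ over $R$ and a function $\sigma : S \rightarrow X(R)$ such that
\begin{enumerate}[label=(\roman*)]
\item the sections $\sigma p$, for $p \in S$, are pairwise disjoint, and
\item $\OO_X(\sigma D)$ is trivial for every principal divisor $D$ supported on $S$.
\end{enumerate}
\end{definition}

If $S$ is finite, a basis for the group of principal divisors supported on $S$ gives contact orders $u$. We write $\DR(S) \subset \MM_{g,S}$ for $\DR_g(u)$. Its $R$-points are the realizations of $S$.

A homomorphism $\iota : k \rightarrow R$ gives a realization of all of $C(k)$, with $X = C_R = C \otimes_\iota R$ and $\sigma p = p_R$. We will prove in Section~\ref{sec:reconstruction} that there are no others.

\begin{theorem} \label{thm:rigidity}
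For every realization $(X, \sigma)$ of $C(k)$ over $R$, there is a unique pair consisting of a ring homomorphism $\iota : k \rightarrow R$ and an isomorphism $f : X \rightarrow C \otimes_\iota R$ such that $f(\sigma p) = p_R$ for all $p \in C(k)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:rigidity}]
Let $k$ be an algebraic closure of the function field of $Z$, and let $(C, p_1, \ldots, p_n)$ be the corresponding marked curve. Every nonzero abelian variety over $k$ has a point of infinite order~\cite{FJ}. It follows that a finitely generated subgroup of $\Pic^0(C)$ whose closure has maximal dimension is dense. We may therefore choose a finite set $S_0 \subset C(k)$, containing the $p_i$ and having more than $2g+2$ elements, such that the divisors of degree $g$ supported on $S_0$ are dense in $\Pic^g(C)$.

The stack $\MM_{g,S_0}$ is a scheme. Let $Z_0$ be the part of the reduced closure of the point $(C, S_0)$ that lies over $Z$. The function field of $Z_0$ is contained in $k$, so $Z_0 \rightarrow Z$ is dominant and generically finite. It suffices to prove the theorem for $Z_0$.

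The schemes $\DR(S)$, for finite $S \supset S_0$, form a filtered inverse system of noetherian schemes. The transition maps are affine, since forgetting a marking from a curve with at least two markings is an affine morphism. Each local ring of the limit carries a realization of $C(k)$, so by Theorem~\ref{thm:rigidity} the map from its spectrum to $\MM_{g,S_0}$ factors through the point $(C,S_0) : \Spec k \rightarrow Z_0$. Hence the limit maps into $Z_0$. The immersion of $Z_0$ in $\MM_{g,S_0}$ is of finite presentation, so there is a finite $S$ such that $\DR(S)$ maps into $Z_0$ \cite[\S 8]{EGA}.

It remains to make the generic fiber finite. Let $W \subset C^{S \smallsetminus S_0}$ be the fiber of $\DR(S)$ over $(C,S_0)$. Its points are the injections $w : S \rightarrow C(k)$ that fix each point of $S_0$ and preserve linear equivalence. It is nonempty; let $d$ be its dimension. Choose $d$ coordinates such that the projection $W \rightarrow C^d$ is dominant. Over a dense open subset $G \subset C^d$, its fibers are finite and nonempty.

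A general point of $\Pic^g(C)^d$ is represented by reduced effective divisors $D_1, \ldots, D_d$ with $h^0(D_j) = 1$ and $D_1 \times \cdots \times D_d \subset G$. By the choice of $S_0$, we can also arrange that each $D_j$ is linearly equivalent to a divisor supported on $S_0$. Choose $w \in W$ lying over a point of $D_1 \times \cdots \times D_d$, and put
\begin{equation*}
S' = w(S) \cup D_1 \cup \cdots \cup D_d .
\end{equation*}
Composition with $w$ gives a morphism $\DR(S') \rightarrow \DR(S)$ over $\MM_{g,S_0}$, so $\DR(S')$ maps into $Z_0$. Its fiber over $(C,S_0)$ contains the inclusion of $S'$ in $C(k)$. If $\sigma$ is any point of this fiber then $\sigma D_j \sim D_j$, so $\sigma$ permutes the points of $D_j$. Thus $\sigma \circ w$ is a point of $W$ lying over $D_1 \times \cdots \times D_d$. This leaves finitely many possibilities for $\sigma$.
\end{proof}

We record two facts for later use. Call a realization $(X,\sigma)$ of $S$ \emph{rank preserving} if $h^0(X_0, \sigma D) = h^0(C, D)$ for every divisor $D$ supported on $S$, where $X_0$ is the closed fiber of $X$.

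\begin{lemma} \label{lem:rank}
Every realization of $C(k)$ is rank preserving.
\end{lemma}
\begin{proof}
Put $e(D) = h^0(X_0, \sigma D) - h^0(C,D)$. We claim that $e(D - p) \leq e(D)$. This is clear if $h^0(D-p) = h^0(D)$. Otherwise some $D' \in |D|$ avoids $p$. Then $\sigma D'$ is a member of $|\sigma D|$ avoiding $\sigma p$, so both terms drop by one. Thus $e$ is monotone. By Riemann--Roch it vanishes in degrees less than $0$ and greater than $2g-2$, so it vanishes identically.
\end{proof}

\begin{lemma} \label{lem:dense}
Let $X$ be a curve of any genus over $R$, with infinitely many pairwise disjoint sections. A morphism from $X$ to a projective $R$-scheme that sends these sections into a closed subscheme factors through that subscheme.
\end{lemma}
\begin{proof}
An equation of the subscheme pulls back to a section of a line bundle that vanishes along all of the given sections. It therefore comes from a section of a line bundle of negative degree, and is zero.
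\end{proof}

\section{Tangent theta divisors}
\label{sec:tangency}

Call a line bundle $L$ of degree $g+1$ on $C$ \emph{simple} if $|L|$ is a pencil without base points and each of its members is either reduced or has one double point and no other multiple point. There are then $4g$ nonreduced members. A general $L$ is simple, since the others have the form $K - E$, $K - E + p$, $3p + E$, or $2p + 2q + E$ with $E$ effective, and each of these families has dimension at most $g-1$.

Let $X$ be a curve of genus $g$ over $R$, with line bundles $L$ and $M$ of degrees $g+1$ and $g-1$. Let $T$ and $T'$ be the preimages of $\Theta$ under the maps $X \times X \rightarrow \Pic^{g-1}$ given by
\begin{equation*}
(p,q) \mapsto L(-p-q) \qquad \text{and} \qquad (p,q) \mapsto M(q-p),
\end{equation*}
and let $F(L,M) = T \cap T'$ be their scheme-theoretic intersection.

\begin{lemma} \label{lem:sum}
Suppose that, on the geometric closed fiber, $L$ is simple and $h^0(M) = 0$. Then $F = F(L,M)$ is finite and flat of degree $2g(g+1)$ over $R$, and
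\begin{equation*}
\det \pr_{1\ast} \OO_F \simeq (L \otimes M)^{g+1}, \qquad
\det \pr_{2\ast} \OO_F \simeq (L \otimes \omega_X \otimes M^{-1})^{g+1} .
\end{equation*}
\end{lemma}
\begin{proof}
On the geometric closed fiber, the monodromy group of $|L|$ is transitive and generated by transpositions, so it is the full symmetric group. Hence $T$, which consists of the pairs $(p,q)$ such that $p+q$ is contained in a member of $|L|$, is irreducible. It meets the diagonal at the ramification points, while $T'$ does not meet the diagonal because $h^0(M) = 0$. So the closed fiber of $F$ is finite. It follows that $F$ is finite and flat, and that it is resolved by the Koszul complex of $T$ and $T'$.

The Koszul complex identifies $\det \pr_{i\ast} \OO_F$ with the Deligne pairing $\langle \OO(T), \OO(T') \rangle$ along $\pr_i$ \cite{Deligne}. Write line bundles additively, with $K = \omega_X$, and use subscripts for pullbacks from the two factors. The pullback of $\OO(\Theta)$ by a family of line bundles is the inverse of its determinant of cohomology, and line bundles on $\Spec R$ are trivial. Therefore
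\begin{equation*}
\OO(T) = L_1 + L_2 - \Delta, \qquad \OO(T') = M_1 + (K-M)_2 + \Delta .
\end{equation*}
Both have degree $g$ on the fibers of either projection. The pairing is bilinear, pairing with $\Delta$ is restriction to the diagonal, and $\Delta|_\Delta = -K$. Along $\pr_1$ and $\pr_2$ we obtain, respectively,
\begin{align*}
gL + gM + L - (K - M) + K & = (g+1)(L + M), \\
gL + g(K-M) + L - M + K & = (g+1)(L + K - M).
\end{align*}
Taking degrees gives the degree of $F$.
\end{proof}

\begin{definition} \label{def:admissible}
A pair $(\alpha, \beta) \in V \times V$ is \emph{admissible} if the following hold.
\begin{enumerate}[label=(\roman*)]
\item The forms $\alpha$, $\beta$, $\alpha + \beta$, and $\alpha - \beta$ are nonzero, and their divisors are reduced and pairwise disjoint.
\item There are effective divisors $P \leq \dv \alpha$ and $Q \leq \dv \beta$ of degree $g-1$, with $h^0(P) = h^0(Q) = 1$, having the following property. For every zero $p$ of $\alpha + \beta$ and every zero $q$ of $\alpha - \beta$, the bundle $L = \OO(P + p + q)$ is simple, the bundle $M = \OO(Q + p - q)$ has no sections, and $F(L,M)$ has length $2$ at $(p,q)$ and is reduced elsewhere.
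\end{enumerate}
\end{definition}

\begin{proposition} \label{prop:admissible}
A pair $(\alpha,\beta)$ that is generic over $k$ is admissible. Consequently, there is a dense open subset $U \subset V \times V$ of admissible pairs that is stable under simultaneous scaling.
\end{proposition}
\begin{proof}
Admissibility is a constructible condition that is invariant under simultaneous scaling, so the second assertion follows from the first. We work over an algebraic closure $k'$ of $k(\alpha,\beta)$.

Condition~(i) follows from Bertini's theorem. A general effective divisor of degree $g-1$ has $h^0 = 1$ and is contained in a unique canonical divisor. The resulting rational map to $|K|$ has finite fibers, so it is dominant. This provides $P$ and $Q$.

Fix $p$ and $q$. The points $[\alpha]$ and $[\alpha + \beta]$ of $|K|$ are generic and independent, and $[\alpha - \beta]$ is a generic member of the base point free pencil that they span. Hence $(P,p,q)$ is generic over $k$. The same holds for $(Q,p,q)$. So each of $L$ and $M$ is generic, $L$ is simple, and $h^0(M) = 0$. By Lemma~\ref{lem:sum}, the scheme $F(L,M)$ is finite. It is the fiber over $b = (L,M)$ of the morphism of $2g$-dimensional $k$-varieties
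\begin{align*}
\pi : C \times C \times \Theta \times \Theta & \longrightarrow \Pic^{g+1} \times \Pic^{g-1} , \\
(p',q',P',Q') & \longmapsto (P' + p' + q',\ Q' + p' - q') .
\end{align*}

The point $\xi = (p,q,P,Q)$ determines $(\alpha,\beta)$ up to simultaneous scaling and is algebraic over that class, so it has transcendence degree $2g-1$. As the fiber is finite, $b$ and all points over it also have transcendence degree $2g-1$. These points are thus generic on divisors. They are smooth points of the source, since $\Theta$ is smooth in codimension one. We are in characteristic zero, so near each of them $\pi$ has the form $(z,w) \mapsto (z^e, w)$ in \'etale coordinates, where $e$ is the length of the fiber at that point. The Jacobian determinant vanishes to order $e-1$. If $e > 1$, the image of $d\pi$ is the tangent space to the divisor with generic point $b$.

Identify the cotangent spaces of the target with $V \times V$. A covector $(\alpha', \beta')$ annihilates the image of $d\pi$ at a smooth point $(p',q',P',Q')$ if and only if
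\begin{equation} \label{eqn:conormal}
\alpha'|_{P'} = 0, \qquad \beta'|_{Q'} = 0, \qquad (\alpha' + \beta')(p') = 0, \qquad (\alpha' - \beta')(q') = 0 .
\end{equation}
In particular, $\pi$ is ramified at $\xi$, and $(\alpha,\beta)$ annihilates the image of $d\pi$ there. If we keep $P$, $Q$, and $q$ fixed and let $p'$ vary near $p$, the Jacobian determinant is a unit times
\begin{equation*}
(\alpha/\beta)(p') + (\alpha/\beta)(q) = (\alpha/\beta)(p') + 1 .
\end{equation*}
This has a simple zero at $p$. Hence $e = 2$ at $\xi$.

Let $(p',q',P',Q')$ be any ramified point over $b$. The image of $d\pi$ there is the same as at $\xi$, so \eqref{eqn:conormal} holds with $(\alpha',\beta') = (\alpha,\beta)$. Put $v = \alpha + \beta$ and $w = \alpha - \beta$, with coordinates $v_i$ and $w_i$ in a basis of $V$. In the identity
\begin{equation*}
(p - p') + (q - q') = P' - P \qquad \text{in } \Pic^0(C)(k'),
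\end{equation*}
the three terms are algebraic over $k(v)$, $k(w)$, and $k(v+w)$, respectively. Pulling back an invariant $1$-form on $\Pic^0(C)$ gives a relation
\begin{equation*}
\sum a_i \, dv_i + \sum b_i \, dw_i = \sum c_i \, (dv_i + dw_i) \qquad \text{in } \Omega_{k'/k},
\end{equation*}
with $a_i$ algebraic over $k(v)$ and $b_i$ algebraic over $k(w)$. Since $v$ and $w$ are independent, $a_i = c_i = b_i$, and this element lies in $k$. The class $p - p'$ is algebraic over the field generated by the ratios of the $v_i$, so $\sum a_i v_i = 0$. Therefore all $a_i$ and $b_i$ vanish. As this holds for every invariant form, the classes $p - p'$ and $q - q'$ are defined over $k$.

Suppose that $p \neq p'$. If $x - y \sim p - p'$, then either $x = p$, or $C$ is hyperelliptic and $x$ is conjugate to $p'$. So this equation for $(x,y)$ has at most two solutions. It is defined over $k$, and hence so is $p$, a contradiction. Thus $p = p'$, and likewise $q = q'$.
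\end{proof}

\section{Harmonic quadruples}
\label{sec:harmonic}

Let $(\alpha,\beta)$ be admissible, and fix $P$ and $Q$ as in Definition~\ref{def:admissible}. Let $S(\alpha,\beta) \subset C(k)$ be the finite set consisting of the zeros of $\alpha$, $\beta$, and $\alpha \pm \beta$, together with the following points for each pair $(p,q)$ of the definition:
\begin{enumerate}[label=(\roman*)]
\item the points of the nonreduced members of $|L|$;
\item for each $(p',q') \in F(L,M)$, the points $p'$ and $q'$ and the points of the effective divisors in the classes $L(-p'-q')$ and $M(q'-p')$.
\end{enumerate}
The last two divisors are unique. This holds by assumption at $(p,q)$, and at a reduced point of $F(L,M)$ both classes must be smooth points of $\Theta$.

\begin{proposition} \label{prop:harmonic}
Let $(X,\sigma)$ be a rank preserving realization of a set $S \supset S(\alpha,\beta)$. Then $\OO_X(\sigma D) \simeq \omega_X$ for every canonical divisor $D$ supported on $S$. Moreover, there are $\tilde\alpha, \tilde\beta \in H^0(X, \omega_X)$ such that
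\begin{equation*}
\dv \tilde\alpha = \sigma \dv \alpha, \qquad \dv \tilde\beta = \sigma \dv \beta, \qquad \dv (\tilde\alpha \pm \tilde\beta) = \sigma \dv (\alpha \pm \beta) .
\end{equation*}
\end{proposition}
\begin{proof}
Fix $(p,q)$, and put $\tilde L = \OO(\sigma(P+p+q))$ and $\tilde M = \OO(\sigma(Q+p-q))$. On the closed fiber, $h^0(\tilde L) = 2$ and $h^0(\tilde M) = 0$. In particular, $\tilde L$ is nonspecial, so $H^0(X, \tilde L)$ is free of rank $2$ and compatible with base change.

Let $D_1, \ldots, D_{4g}$ be the nonreduced members of $|L|$, with double points $r_j$. The $\sigma D_j$ are pairwise disjoint divisors of sections of $\tilde L$, so $\tilde L$ is generated by its sections. The Wronskian of a basis is a section of $\omega_X \otimes \tilde L^2$, which has degree $4g$. It is nonzero on the closed fiber and vanishes along each $\sigma r_j$, so its divisor is $\sum \sigma r_j$. Hence $\tilde L$ is simple on the closed fiber. Since $\sum r_j - 2(P+p+q)$ is a canonical divisor on $C$, the first assertion also follows.

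By Lemma~\ref{lem:sum}, the scheme $\tilde F = F(\tilde L, \tilde M)$ is finite and flat of degree $N = 2g(g+1)$. The scheme $F(L,M)$ has $N-1$ points $(p',q')$. Each section $(\sigma p', \sigma q')$ lies in $\tilde F$, because the two line bundles associated with it are represented by relative effective divisors. These sections are disjoint, so there is an exact sequence
\begin{equation} \label{eqn:residual}
0 \rightarrow I \rightarrow \OO_{\tilde F} \rightarrow \prod_{(p',q')} R \rightarrow 0 ,
\end{equation}
with $I$ free of rank $1$ over $R$. The action of $\OO_{\tilde F}$ on $I$ is given by a homomorphism to $R$, that is, by a section $(\tilde p, \tilde q)$ of $\tilde F$. Applying Lemma~\ref{lem:sum} on $X$ and on $C$, we find
\begin{equation*}
(\tilde L \otimes \tilde M)^{g+1} \simeq \OO\Bigl(\tilde p + \sum_{(p',q')} \sigma p'\Bigr), \qquad (L \otimes M)^{g+1} \simeq \OO\Bigl(p + \sum_{(p',q')} p'\Bigr) .
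\end{equation*}
Since $\sigma$ preserves linear equivalence, $\OO(\tilde p) \simeq \OO(\sigma p)$. The Abel map $X \rightarrow \Pic^1$ is a closed immersion, so $\tilde p = \sigma p$. The second projection, together with the first assertion, gives $\tilde q = \sigma q$.

It follows that $I^2 = 0$, and that $\tilde F$ is $\Spec(R \oplus I)$ near the section $(\sigma p, \sigma q)$. The conormal module of this section in $\tilde F$ is therefore free of rank $1$. It is the cokernel of the $2 \times 2$ matrix of differentials of the equations of $\tilde F$, so that matrix has determinant zero.

We compute the matrix. Choose forms $\tilde\alpha$ and $\tilde\beta$ with divisors $\sigma \dv \alpha$ and $\sigma \dv \beta$. Since $h^0(\sigma P) = 1$ on the closed fiber, restriction from $H^0(X,\omega_X)$ to $\sigma P$ is surjective, and its kernel is generated by $\tilde\alpha$. The differential at $\OO(\sigma P)$ of a local equation for $\Theta$ is an element of $H^0(X,\omega_X)$. It lies in this kernel, because the sum map from $X^{g-1}$ factors through $\Theta$. It is nonzero on the closed fiber, by Riemann's singularity theorem. So it is a unit multiple of $\tilde\alpha$. The same applies to $Q$ and $\tilde\beta$. Up to scaling the rows by units, the matrix is
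\begin{equation*}
\begin{pmatrix} \tilde\alpha(\sigma p) & \tilde\alpha(\sigma q) \\ \tilde\beta(\sigma p) & -\tilde\beta(\sigma q) \end{pmatrix} ,
\end{equation*}
and its entries are units. Thus $(\tilde\alpha/\tilde\beta)(\sigma p) = -(\tilde\alpha/\tilde\beta)(\sigma q)$.

This holds for every pair $(p,q)$. After rescaling $\tilde\beta$, we may assume that $\tilde\alpha/\tilde\beta$ is $-1$ along every $\sigma p$ and $1$ along every $\sigma q$. Each of $\tilde\alpha \pm \tilde\beta$ is nonzero on the closed fiber and vanishes along the required $2g-2$ disjoint sections, so it has the required divisor.
\end{proof}

The auxiliary points of $S(\alpha,\beta)$ have no moduli of their own.

\begin{lemma} \label{lem:unramified}
Let $\sigma$ be a realization of $S(\alpha,\beta)$ on the constant curve $C_{k[\epsilon]}$, where $\epsilon^2 = 0$, that reduces to the inclusion modulo $\epsilon$. If $\sigma$ takes the zeros of $\alpha$, $\beta$, and $\alpha \pm \beta$ to constant sections, then all of its sections are constant.
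\end{lemma}
\begin{proof}
In the notation of the last proof, $\tilde L$, $\tilde M$, and $\tilde F$ are constant. The divisor $\sum \sigma r_j$ of the Wronskian is constant, and so is the member $\sigma D_j$ of $|\tilde L|$ through $\sigma r_j$. A section of $\tilde F$ through a reduced point is constant. The unique effective divisors in the classes $\tilde L(-\sigma p' - \sigma q')$ and $\tilde M(\sigma q' - \sigma p')$ are then constant as well. Finally, in characteristic zero, if a sum of disjoint sections with positive multiplicities is a constant divisor, then each of the sections is constant.
\end{proof}

\section{A counterexample: low genus}
\label{sec:example}

The construction above needs a line in the canonical system, and nothing can replace it when $g \leq 1$. In genus $0$ we have $\DR_0(u) = \MM_{0,m}$. In genus $1$, take the first marking as the origin and let $\mathcal E$ be the universal curve over $\MM_{1,1}$. Then $\DR_1(u)$ is open in the kernel of a homomorphism $\mathcal E^{m-1} \rightarrow \mathcal E^r$ given by an integer matrix, so it is smooth over $\MM_{1,1}$. Theorem~\ref{thm:main} therefore fails for the points of $\MM_{0,4}$ and $\MM_{1,1}$, and Theorem~\ref{thm:murphy} fails too. So does Theorem~\ref{thm:rigidity}: every injective homomorphism between the groups of points of two elliptic curves is a realization.

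Belyi's theorem does hold in genus $1$, which shows that Corollary~\ref{cor:belyi} is not a restatement of it. Indeed, in any genus the divisors of a Belyi function $f$ and of $1-f$ impose at most $2g$ conditions on $\MM_{g,m}$. Here $m \geq 3$, so the resulting locus has dimension at least $g$ at every point.

\section{Reconstruction}
\label{sec:reconstruction}

We now prove Theorem~\ref{thm:rigidity}. Fix a realization $(X,\sigma)$ of $C(k)$ over $R$. By Lemma~\ref{lem:rank}, Proposition~\ref{prop:harmonic} applies to every pair in the open set $U$ of Proposition~\ref{prop:admissible}.

Put $\tilde V = H^0(X,\omega_X)$. For each nonzero $\alpha \in V$, there is a form $\tilde\alpha \in \tilde V$ with divisor $\sigma \dv \alpha$, unique up to $R^\ast$. Trivialize the cotangent space at each $p \in C(k)$ and along each $\sigma p$, so that $\alpha(p) \in k$ and $\tilde\alpha(\sigma p) \in R$. The latter is zero if $\alpha(p) = 0$ and is a unit otherwise. Define
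\begin{equation*}
E_p = \{ \alpha \in V : \alpha(p) = 1 \}, \qquad s_p : E_p \rightarrow \tilde V, \quad s_p(\alpha) = \tilde\alpha / \tilde\alpha(\sigma p) .
\end{equation*}

\begin{lemma} \label{lem:affine}
For almost all $p$, the identity
\begin{equation} \label{eqn:jensen}
s_p(\alpha) + s_p(\beta) = 2 s_p\bigl((\alpha + \beta)/2\bigr)
\end{equation}
holds for general $(\alpha,\beta) \in E_p \times E_p$, and $s_p$ agrees with a $\Q$-affine function on a dense open subset of $E_p$.
\end{lemma}
\begin{proof}
If $U$ does not meet $E_p \times E_p$, then its complement contains the hyperplane $\alpha(p) = \beta(p)$. This happens for only finitely many $p$. Take any other $p$, and let $(\alpha,\beta) \in U \cap (E_p \times E_p)$. Since $\alpha - \beta$ vanishes at $p$, the forms of Proposition~\ref{prop:harmonic} satisfy $\tilde\alpha(\sigma p) = \tilde\beta(\sigma p)$. This gives \eqref{eqn:jensen}.

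Let $E^\circ$ be the image of $U \cap (E_p \times E_p)$ in the first factor. If $\alpha$ and $\alpha + h$ lie in $E^\circ$, then for general $\beta$ we may apply \eqref{eqn:jensen} to $(\alpha + h, \beta)$ and to $(\alpha, \beta + h)$. We obtain
\begin{equation*}
s_p(\alpha + h) - s_p(\alpha) = s_p(\beta + h) - s_p(\beta) .
\end{equation*}
So the left side depends only on $h$. It is additive in $h$, as one sees by choosing $\alpha$ with $\alpha$, $\alpha + h$, and $\alpha + h + h'$ all in $E^\circ$.
\end{proof}

Fix a point $p_0$ as in the lemma. Let $s : E_{p_0} \rightarrow \tilde V$ be a $\Q$-affine function that agrees with $s_{p_0}$ on a dense open subset $E^\circ$.

\begin{lemma} \label{lem:field}
For almost all $p$, there are a ring homomorphism $\iota_p : k \rightarrow R$ and a unit $c_p \in R^\ast$ such that $s(\alpha)(\sigma p) = c_p \, \iota_p(\alpha(p))$ for all $\alpha \in E_{p_0}$.
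\end{lemma}
\begin{proof}
For almost all $p$, Lemma~\ref{lem:affine} applies to $p$, and $\alpha(p) = 0$ defines a hyperplane in $E_{p_0}$ that meets $E^\circ$. The $\Q$-affine function $\alpha \mapsto s(\alpha)(\sigma p)$ vanishes on a dense open subset of this hyperplane. Every point of the hyperplane is the midpoint of two points of that subset, so the function vanishes on the whole hyperplane. It therefore has the form $\tau(\alpha(p))$, with $\tau : k \rightarrow R$ additive.

For general $\alpha \in E_p$ we have $\alpha/\alpha(p_0) \in E^\circ$. Hence $\tau(1/\alpha(p_0))$ is a unit, with inverse $s_p(\alpha)(\sigma p_0)$. Evaluating \eqref{eqn:jensen} along $\sigma p_0$ gives
\begin{equation*}
\tau(a)^{-1} + \tau(b)^{-1} = \tau\Bigl(\frac{ab}{a+b}\Bigr)^{-1} \qquad \text{for general } (a,b) \in k^2 .
\end{equation*}
We finish as in Hua's theorem on additive maps preserving inverses. Substituting $b = c - a$ and clearing denominators gives $\tau(a^2/c)\,\tau(c) = \tau(a)^2$ for general $(a,c)$. Fix a general $c$ and put $\iota_p(t) = \tau(ct)/\tau(c)$. Then $\iota_p$ is additive, $\iota_p(1) = 1$, and $\iota_p(t^2) = \iota_p(t)^2$ for almost all $t$. Both sides are homogeneous of degree $2$ over $\Q$, so they agree for all $t$. By polarization, $\iota_p$ is a ring homomorphism, and $\tau$ is a unit multiple of it.
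\end{proof}

\begin{lemma} \label{lem:canonical}
There are a ring homomorphism $\iota : k \rightarrow R$ and bases of $V$ and $\tilde V$ such that the canonical maps $\kappa_C : C \rightarrow \PP^{g-1}_k$ and $\kappa_X : X \rightarrow \PP^{g-1}_R$ satisfy $\kappa_X(\sigma p) = \kappa_C(p)_R$ for almost all $p$.
\end{lemma}
\begin{proof}
Change the trivializations along the $\sigma p$ so that all $c_p = 1$. Among the points of Lemma~\ref{lem:field}, choose $p_1, \ldots, p_{g-1}$ so that the evaluations $\ev_{p_0}, \ldots, \ev_{p_{g-1}}$ form a basis of $V^\ast$. By Lemma~\ref{lem:rank}, the $\ev_{\sigma p_i}$ form a basis of $\tilde V^\ast$. For any point $p$ as in Lemma~\ref{lem:field}, write $\ev_p = \sum a_i \ev_{p_i}$ and $\ev_{\sigma p} = \sum \tilde a_i \ev_{\sigma p_i}$. Evaluating the second identity on the image of $s$ gives
\begin{equation*}
\iota_p\Bigl(a_0 + \sum_{i \geq 1} a_i t_i\Bigr) = \tilde a_0 + \sum_{i \geq 1} \tilde a_i \, \iota_{p_i}(t_i) \qquad \text{for all } t \in k^{g-1} .
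\end{equation*}
Thus $\tilde a_i = \iota_p(a_i)$ for all $i$. If $a_1 \neq 0$, which holds for almost all $p$, then also $\iota_p = \iota_{p_1}$. Take $\iota = \iota_{p_1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}]
We first construct $f : X \rightarrow C_R$ with $f(\sigma p) = p_R$ for almost all $p$. By Lemmas~\ref{lem:canonical} and~\ref{lem:dense}, the map $\kappa_X$ factors through $\kappa_C(C)_R$. This gives $f$ if $C$ is not hyperelliptic.

Suppose that $C$ is hyperelliptic, with double cover $x : C \rightarrow \PP^1$. Then we have a double cover $\tilde x : X \rightarrow \PP^1_R$ with $\tilde x(\sigma p) = x(p)_R$ for almost all $p$. Let $L$ be a simple line bundle that is not isomorphic to its hyperelliptic conjugate. Pushforward of divisors defines a map
\begin{equation*}
\nu : |L| \rightarrow \Sym^{g+1} \PP^1 = \PP^{g+1} ,
\end{equation*}
which is given by quadratic forms, being the norm along a double cover. Distinct members of $|L|$ are disjoint, so two of them with the same image would be conjugate. Hence $\nu$ is injective, and it is an isomorphism onto a conic.

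The divisors $\sigma D$, for $D \in |L|$, all belong to a single line bundle $\tilde L$. As in the proof of Proposition~\ref{prop:harmonic}, $|\tilde L| \simeq \PP^1_R$ is a pencil without base points, and the $\sigma D$ are pairwise disjoint sections of it. Pushforward along $\tilde x$ defines a map $|\tilde L| \rightarrow \PP^{g+1}_R$ sending $\sigma D$ to $\nu(D)_R$ for almost all $D$. By Lemma~\ref{lem:dense} it factors through the conic $|L|_R$. The composition $X \rightarrow |\tilde L| \rightarrow |L|_R$ sends $\sigma p$ to the image of $p_R$ under $C_R \rightarrow |L|_R$, for almost all $p$.

For each effective divisor $E$ of degree $2$, a general $L$ has $h^0(L(-E)) = 0$. By quasicompactness of $\Sym^2 C$, finitely many of the pencils above embed $C$ in a product of lines. The corresponding map from $X$ factors through $C_R$, by Lemma~\ref{lem:dense} again. This gives $f$.

In both cases, the closed fiber of $f$ is a nonconstant map between curves of the same genus $g \geq 2$ in characteristic zero. So it is an isomorphism, and therefore so is $f$. Any $p \in C(k)$ is linearly equivalent to a divisor that avoids the finitely many exceptional points. Hence $\OO(f(\sigma p)) \simeq \OO(p_R)$, and $f(\sigma p) = p_R$.

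For uniqueness, choose a nonconstant $x : C \rightarrow \PP^1$. The map $x_R \circ f$ is determined by its fibers over $0$, $1$, and $\infty$, hence by $\sigma$. Its value along $\sigma p$ is $\iota(x(p))$, so $\iota$ is determined by $\sigma$. Then $f$ is determined by Lemma~\ref{lem:dense}.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Singularities}
\label{sec:murphy}

Proposition~\ref{prop:harmonic} allows us to impose harmonic relations among canonical divisors, and these can encode arbitrary equations. However, the auxiliary points of two relations might coincide by accident, and identifying them could impose an unwanted condition. We avoid this by encoding the equations so that any two of the relations, taken by themselves, are in generic position. Flat connections provide such an encoding.

Let $G = \mathrm{PGL}_2$, and let $(Y,y)$ be as in Theorem~\ref{thm:murphy}. By a \emph{germ} we mean the formal neighborhood of a complex point. The following is a simple case of the universality of representation schemes~\cite{KM}.

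\begin{lemma} \label{lem:group}
There are a finitely presented group $\Gamma$ and a representation $\rho : \Gamma \rightarrow G(\CC)$ at which the germ of $\Hom(\Gamma, G)$ is isomorphic to that of $G \times Y$ at $(1,y)$.
\end{lemma}
\begin{proof}
We may assume that $Y \subset \Gm^l$ is defined by finitely many polynomials $\sum_e c_e \lambda^e$ with integer coefficients. Let $\Gamma$ have generators $a, t_0, \ldots, t_l$ and relations
\begin{equation*}
t_0 a t_0^{-1} = a^2, \qquad t_0 t_i = t_i t_0, \qquad \prod_e t^e a^{c_e} (t^e)^{-1} = 1 .
\end{equation*}
There is one relation of the last kind for each polynomial, with $t^e = t_1^{e_1} \cdots t_l^{e_l}$ and the product taken in any order. Let $\rho$ send $a$, $t_0$, and $t_i$ to $z \mapsto z+1$, $z \mapsto 2z$, and $z \mapsto y_i z$.

Consider a deformation of $\rho$ over an artinian ring. After conjugation, $t_0$ is $z \mapsto \mu z$, and then $t_i$ is $z \mapsto \lambda_i z$. Lift $a$ to an element of $\mathrm{SL}_2$ with unipotent reduction. From $\tr a = \tr a^2 = (\tr a)^2 - 2$ we get $\tr a = 2$, so $a = 1 + N$ with $N^2 = 0$. The first relation becomes $t_0 N t_0^{-1} = 2N$. The upper right entry of $N$ is a unit, so $\mu = 2$, and then the other entries of $N$ vanish. Thus there is a unique conjugation, trivial on the closed point, that makes $t_0$ and $a$ constant. The remaining relations say that $\lambda \in Y$.
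\end{proof}

Let $\Sigma$ be a finite connected simplicial complex of dimension $2$ with fundamental group $\Gamma$, and order its vertices. Let $\Flat(\Sigma)$ be the scheme of tuples $(\gamma_{ij})$ in $G$, indexed by the edges $i<j$, such that $\gamma_{ij} \gamma_{jl} = \gamma_{il}$ for every triangle $i<j<l$. It is the product of $\Hom(\Gamma,G)$ and a power of $G$.

Start with a point of $\Flat(\Sigma)$ having holonomy $\rho$, and apply a gauge transformation that is generic over its field of definition. Call the result $\gamma$. If $\Sigma' \subset \Sigma$ is a union of at most two simplices, its components are simply connected. So $\Flat(\Sigma')$ is a power of $G$ on which the gauge group acts transitively, and therefore
\begin{equation} \label{eqn:generic}
\text{the restriction of $\gamma$ is a generic point of $\Flat(\Sigma')$ over $\Q$.}
\end{equation}

Four points of a projective space are \emph{harmonic} if they have the form $[\alpha]$, $[\beta]$, $[\alpha + \beta]$, $[\alpha - \beta]$, with $\alpha$ and $\beta$ linearly independent. The fourth is called the conjugate of the third with respect to the first two. Given a finite set of labels and a set $\mathcal Q$ of quadruples of labels, a \emph{$\mathcal Q$-configuration} assigns a point to each label so that every quadruple in $\mathcal Q$ is harmonic.

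\begin{lemma} \label{lem:staudt}
There is a set $\mathcal Q$ of quadruples, involving all of the labels, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item In any family of projective spaces, an open subscheme of the scheme of $\mathcal Q$-configurations is the product of the scheme of linear embeddings of $\PP^1$ and a neighborhood of $\gamma$ in $\Flat(\Sigma)$.
\item Under this identification, each quadruple $\mathfrak q \in \mathcal Q$ is the image of four points of $\PP^1$ that are rational functions, over $\Q$, of the restriction of the connection to a single simplex $\Sigma_{\mathfrak q}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We recall von Staudt's construction. On $\PP^1$, the conjugate of $\infty$ with respect to $z$ and $z'$ is $(z+z')/2$. The conjugate of $z'$ with respect to $z$ and $\infty$ is $2z - z'$, and its conjugate with respect to $\pm z$ is $z^2/z'$. A set containing $0$, $1$, and $\infty$ that is closed under conjugation therefore consists of a field and $\infty$. So every rational function over $\Q$ can be obtained from its variables and $0$, $1$, $\infty$ by a sequence of conjugations.

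Begin with labels $0$, $1$, and $\infty$, and with three labels for each edge, representing $\gamma_{ij}(0)$, $\gamma_{ij}(1)$, and $\gamma_{ij}(\infty)$. For each of these labels $z$ other than $0$ and $\infty$, introduce a label $-z$ and the quadruple $(0,\infty,z,-z)$. This forces all of the points to lie on one line, which the first three labels identify with $\PP^1$.

For a triangle $i<j<l$, the images of $0$, $1$, and $\infty$ under $\gamma_{ij}\gamma_{jl}$ are rational functions of the six points attached to the edges $ij$ and $jl$. Construct each of them by conjugations, using a new label for each intermediate point and the appropriate label of the edge $il$ for the last. Add the resulting quadruples to $\mathcal Q$. By \eqref{eqn:generic}, the six points are algebraically independent at $\gamma$, so each step is applied to three distinct points there. Near $\gamma$, these quadruples determine the new points and impose exactly the equation $\gamma_{ij}\gamma_{jl} = \gamma_{il}$.
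\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:murphy}]
Let $B$ be a smooth irreducible $\Q$-variety that is \'etale over the stack of curves of genus $g$ equipped with a linear embedding $\PP^1 \rightarrow |K|$. Choose a complex point $b$ of $B$ that is generic over $\Q(\gamma)$, and let $C$ be its curve. Then $(b,\gamma)$ gives a $\mathcal Q$-configuration in $|K_C|$. Let $H$ be the space of deformations of $C$ together with this configuration. By Lemma~\ref{lem:staudt}, it is the germ of $B \times \Flat(\Sigma)$ at $(b,\gamma)$. By Lemma~\ref{lem:group}, it is the product of the germ of $Y$ and a smooth germ. We will identify it with a germ of some $\DR_g(u)$.

Because the embedding of $\PP^1$ is generic, Proposition~\ref{prop:admissible} shows that each $\mathfrak q \in \mathcal Q$ comes from an admissible pair $(\alpha,\beta)$. Put $S_{\mathfrak q} = S(\alpha,\beta)$ and $S = \bigcup S_{\mathfrak q}$. Let $u$ be the contact orders given by a basis of the group generated by the principal divisors that are supported on a single $S_{\mathfrak q}$. Let $D$ be the germ of $\DR_g(u)$ at $(C,S)$.

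A point of $D$ with values in an artinian ring restricts to a realization of each $S_{\mathfrak q}$. This realization is rank preserving, since its closed fiber is $(C,S_{\mathfrak q})$ itself. Proposition~\ref{prop:harmonic} therefore gives a morphism $\varphi : D \rightarrow H$. By Lemma~\ref{lem:unramified}, it is injective on tangent spaces, so it is a closed immersion. It remains to construct a section of $\varphi$.

For $\mathfrak q, \mathfrak q' \in \mathcal Q$, put $\Sigma' = \Sigma_{\mathfrak q} \cup \Sigma_{\mathfrak q'}$. By \eqref{eqn:generic}, the image of $(b,\gamma)$ in the smooth $\Q$-variety $B \times \Flat(\Sigma')$ is generic. The points of $S_{\mathfrak q} \cup S_{\mathfrak q'}$ are algebraic over its function field. They therefore spread out, over an \'etale neighborhood, to disjoint sections of the universal curve. These sections satisfy all of the linear equivalences that hold among the points, and the zeros of the forms in $\mathfrak q$ and $\mathfrak q'$ spread out to the corresponding divisors of the universal configuration. Pull the sections back to $H$.

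The section so obtained from a point of $S_{\mathfrak q}$ does not depend on $\mathfrak q'$, because it is already defined over an \'etale neighborhood in $B \times \Flat(\Sigma_{\mathfrak q})$. In particular, a point of $S_{\mathfrak q} \cap S_{\mathfrak q'}$ receives the same section from $\mathfrak q$ and from $\mathfrak q'$. We thus obtain a section over $H$ for each point of $S$, and these sections satisfy the equations of $\DR_g(u)$. This is the required section of $\varphi$.
\end{proof}

\end{document}
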